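\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{3pt}{}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Frob}{\mathrm{Frob}}
\renewcommand{\bar}{\overline}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On the stable range of Hurwitz spaces and the regular inverse Galois problem over finite fields}
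\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the homology of the Hurwitz spaces of connected $G$-covers stabilizes with slope $3$ for every finite group $G$. The proof combines the qualitative stability theorems of Landesman and Levy with an induction over arc complexes whose labels are restricted to arbitrary subsets of $G$. It follows that $G$ occurs regularly as a Galois group over $\FF_q(t)$ whenever $q$ is prime to $|G|$ and $q>(2|G|)^{12}$. We also obtain the Cohen--Lenstra moments over $\FF_q(t)$ under a polynomial condition on $q$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $G$ be a finite group, generated by a union $c=c_1\cup\dots\cup c_k$ of nontrivial conjugacy classes. The braid group on $N$ strands acts on $c^N$ through the moves
$$(\dots,x,y,\dots)\longmapsto(\dots,xyx^{-1},x,\dots).$$
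Let $n=(n_1,\dots,n_k)$ have positive entries with sum $N$. The tuples which generate $G$ and have $n_\lambda$ entries in $c_\lambda$ define a finite covering $\Hur_n$ of the space of configurations of $N$ points in the plane. This \emph{Hurwitz space} classifies connected pointed $G$-covers. It maps to the space $\Conf_n$ of configurations with $n_\lambda$ points of colour $\lambda$.

Hurwitz spaces matter in Galois theory because their rational points give regular Galois extensions. For special groups such points come from rigidity or from Katz' middle convolution. In this way Dettweiler's determinant formula \cite{Det} leads to the realization of $\mathrm{SL}_m(\FF_q)$ over $\QQ(t)$ for odd $q$ and $m>8\varphi(q-1)+11$, see \cite{DR}. For an arbitrary group no such construction is known, but over a finite field one can count points. By Fried and V\"olklein \cite{FV} and Pop \cite{Pop}, every $G$ occurs regularly over $\FF_q(t)$ for all sufficiently large $q$. The Lang--Weil estimates behind this result involve coverings whose degree is exponential in the number of branch points. For general $G$ they lead to a bound on $q$ which is exponential in a power of $|G|$.

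Ellenberg, Venkatesh and Westerland \cite{EVW} introduced a finer way of counting, through homological stability, which they proved for a single class satisfying a non-splitting condition (see also \cite{RW}). Landesman and Levy \cite{LL1,LL2} proved stability for all $G$ and $c$ and computed the stable rational homology. In these results $H_i$ is stable for $n_\lambda>Ii+J$, with a slope $I$ that depends on $G$. This slope enters the \emph{exponent} of the resulting condition on $q$.

\medskip
The purpose of this paper is to show that the slope does not depend on the group. We prove the following.

\begin{enumerate}
\item Appending an element of $c_\lambda$ induces an isomorphism on $H_i(\Hur_n;\ZZ)$ as soon as
$$n_\lambda\geq 3i+4|c|$$
(Thm.~\ref{thmint}).
\item Every component of $\Hur_n$ has the same $i$-th rational homology as $\Conf_n$, provided that for each proper normal subgroup of $G$ at least $3i+4|c|+4$ of the branch cycles lie outside it (Thm.~\ref{thmrat}). No single class needs to occur often.
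\item For a finite abelian $\ell$-group $A$, the $A$-moment predicted by Cohen and Lenstra holds over $\FF_q(t)$ if $\ell$ and $q$ are odd, $\ell\nmid q(q-1)$ and $q>(2|A|)^6$ (Cor.~\ref{corCL}). For $q$ sufficiently large in terms of $A$ this is due to Landesman and Levy \cite{LL0}.
\end{enumerate}

The main application of (ii) is Thm.~\ref{thmgalois}: \emph{Let $G$ be any finite group and let $q$ be a prime power with $\gcd(q,|G|)=1$ and
$$q>(2|G|)^{12}.$$
Then $G$ occurs regularly as a Galois group over $\FF_q(t)$. In particular, $G$ occurs regularly over every field of characteristic $p>(2|G|)^{12}$.} This falls short of the full regular inverse Galois problem. Nothing is proved here over $\QQ$, for small $q$, or in characteristics dividing $|G|$.

\medskip
The theorems of Landesman and Levy are an essential input, but only in their qualitative form. The resolution by arc complexes goes back to Hatcher and Wahl \cite{HW} and, for Hurwitz spaces, to \cite{EVW}. The idea that the stabilization maps should be analysed subrack by subrack comes from \cite{LL1}. The new step is Prop.~\ref{propind}, a descending induction over all sets of labels. It is arranged so that the size of $c$ is paid for once, and not in every homological degree.

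\section{General notation and conventions}

\subsection{Tuples.}\label{sectuples}
Throughout, $G\neq 1$ is a finite group and $c_1,\dots,c_k$ are distinct nontrivial conjugacy classes whose union $c$ generates $G$. Let $e_1,\dots,e_k$ be the standard basis of $\ZZ^k$. We put $e_x=e_\lambda$ for $x\in c_\lambda$. The \emph{multidegree} of a tuple $t=(t_1,\dots,t_p)\in c^p$ is $e_t=\sum_j e_{t_j}$. For $n\in\ZZ^k$ and a union of classes $T\subseteq c$ we write
$$|n|=\sum_\lambda n_\lambda,\qquad n_T=\sum_{c_\lambda\subseteq T}n_\lambda,\qquad
\nu(n)=\min_{G_0}\ \sum_{c_\lambda\not\subseteq G_0}n_\lambda,$$
where $G_0$ runs through the proper normal subgroups of $G$.

A subset $R\subseteq c$ is \emph{closed} (a subrack) if $xyx^{-1}\in R$ for all $x,y\in R$. Conjugation by an element of $R$ then permutes both $R$ and $c\setminus R$. The \emph{support} of a tuple is the smallest closed set containing its entries. It is invariant under braids. A tuple is \emph{full} if its support is $c$. Equivalently, it generates $G$ and meets every $c_\lambda$.

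The space $\Hur_n$ is the covering of the configuration space attached to the set of full tuples of multidegree $n$. It is empty unless all $n_\lambda\geq1$. Appending $x\in c$ on the right defines
$$s_x:H_i(\Hur_n)\longrightarrow H_i(\Hur_{n+e_x}).$$

\subsection{Discs and arcs.}\label{secarcs}
A \emph{marked disc} is a closed disc $D$ with a finite set $\Sigma$ of interior points and a base interval $J\subset\partial D$. Its braid group $\Br(D)$ is the mapping class group of $(D,\Sigma)$ relative to $\partial D$. An \emph{arc} is an embedded path from $\partial D$ to a point of $\Sigma$ which otherwise avoids $\partial D\cup\Sigma$. A \emph{system} is a set of arcs with distinct end points in $\Sigma$ which are disjoint except possibly at their initial points. Systems are taken up to isotopy. Those starting on $J$ are ordered from left to right.

A \emph{cover} of $D$ is a homomorphism $\rho:\pi_1(D\setminus\Sigma,J)\to G$ which sends the simple loops around the points of $\Sigma$ into $c$. The \emph{label} of an arc starting on $J$ is the value of $\rho$ on the loop which follows the arc, encircles its end point and returns. Orientations are chosen so that sliding an arc with label $y$ over its left neighbour with label $x$ changes $(x,y)$ into $(xyx^{-1},x)$. A system reaching all of $\Sigma$ identifies covers with tuples, compatibly with the braid action. So we may speak of the multidegree, the support and the fullness of a cover.

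Let $\sigma$ be a system starting at an interior point $b$ of $J$. Removing a thin neighbourhood of $\sigma$ leaves a marked disc $D_\sigma$. Its base interval is the part of $J$ to the left of $b$, unless we say otherwise. We use the following standard facts. The group $\Br(D)$ is transitive on the systems of $p$ arcs starting at $b$, and the stabilizer of $\sigma$ is $\Br(D_\sigma)$. The systems disjoint from $\sigma$ are the systems in $D_\sigma$. Restriction identifies the covers of $D$ having prescribed labels on $\sigma$ with the covers of $D_\sigma$.

\begin{prop}[Hatcher, Wahl]\label{propHW}
Let $\Delta\subset\partial D$ be finite and nonempty, and let $\Sigma'\subseteq\Sigma$ have $m$ elements. The simplicial complex of systems of arcs from $\Delta$ to $\Sigma'$ has reduced homology only in degree $m-1$. The same holds if every arc is decorated with an element of a nonempty finite set depending on its end point.
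\end{prop}

\begin{proof}
The complex has dimension $m-1$ and is $(m-2)$-connected by \cite{HW}, Prop.~7.2, applied to $D$ with small discs around $\Sigma\setminus\Sigma'$ removed. Its links are complexes of the same kind, so it is Cohen--Macaulay. The decorated complex is a complete join complex over it, and \cite{HW}, Prop.~3.5, applies.
\end{proof}

\subsection{Stable homology and lifting invariants.}

\begin{thm}[Landesman, Levy]\label{thmLL}
For every $i\geq0$ there is a number $n_0=n_0(i,G,c)$ such that the following holds for all $n\in\ZZ_{\geq1}^k$.
\begin{enumerate}
\item If $x\in c_\lambda$ and $n_\lambda\geq n_0$, then $s_x:H_i(\Hur_n;\ZZ)\to H_i(\Hur_{n+e_\lambda};\ZZ)$ is bijective.
\item If the classes $c_\lambda$ with $n_\lambda\geq n_0$ generate $G$, then $H_i(Z;\QQ)\to H_i(\Conf_n;\QQ)$ is bijective for every component $Z$ of $\Hur_n$.
\end{enumerate}
\end{thm}

Part (i) is the stability theorem of \cite{LL1}. In \cite{LL2} the following is shown for any finite rack $c$ and any component $c_\lambda$ of it: if $n_\lambda$ is large in terms of $i$, then passing from $c$ to its quotient by the action of $c_\lambda$ does not change the $i$-th rational homology of a component of the Hurwitz space. Applying this successively to classes which generate $G$, one arrives at the trivial rack with $k$ elements, whose Hurwitz space is $\Conf_n$. This is (ii). Note that (i), for $G=(\ZZ/2)^k$ and $c$ a basis, contains the classical stability of the spaces $\Conf_n$.

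\medskip
Let $\Gamma$ be the group with generators $[x]$, $x\in c$, and relations $[x][y]=[xyx^{-1}][x]$. Let $\Gamma_n$ be the set of its elements of multidegree $n$. The \emph{lifting invariant} of a tuple $(x_1,\dots,x_N)$ is $[x_1]\cdots[x_N]\in\Gamma$, cf.~\cite{Wood}. It is invariant under braids. For $R=c$ the next lemma is the theorem of Conway and Parker (see \cite{FV}, \cite{Wood}).

\begin{lem}\label{lemCP}
Let $R\subseteq c$ be a union of classes which generates $G$. If $n\in\ZZ^k_{\geq1}$ and $n_\lambda\geq n_0(0,G,c)$ for all $c_\lambda\subseteq R$, then the lifting invariant is a bijection $\pi_0(\Hur_n)\to\Gamma_n$.
\end{lem}

\begin{proof}
Let $S$ be the monoid of braid orbits of all tuples in $c$. It has the same presentation as $\Gamma$. The element $z=\prod_{x\in R}[x]^{\mathrm{ord}(x)}$ is central in $S$. Let $S'=S[z^{-1}]$. Its part $S'_n$ of multidegree $n$ is the direct limit of the sets $\pi_0(\Hur_{n+m\deg z})$ under multiplication by $z$. This limit equals $\pi_0(\Hur_n)$ by Thm.~\ref{thmLL}(i). So we have to show that $S'_n\to\Gamma_n$ is bijective.

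The $[x]$ with $x\in R$ are invertible in $S'$. They generate a group $V$ with a surjection $V\to G$, $v\mapsto\bar v$. For each $x\in c$ choose a preimage $\tilde x\in V$. The defining relations give
\begin{equation}\label{eqrel}
v[x]v^{-1}=[\bar vx\bar v^{-1}],\qquad [x]v=\tilde xv\tilde x^{-1}[x]\qquad(v\in V,\ x\in c).
\end{equation}
In particular the kernel of $V\to G$ is central in $S'$. For each $c_\lambda\not\subseteq R$ fix $x_\lambda\in c_\lambda$, and put $r=\prod[x_\lambda]^{n_\lambda}$. Using \eqref{eqrel} we can replace the letters outside $R$ by the $x_\lambda$, reorder them, and move all factors from $V$ to the left. So every element of $S'_n$ has the form $vr$. Likewise, the image of $V$ in $\Gamma$ is normal and the quotient is free abelian on the $[x_\lambda]$. Hence $S'_n\to\Gamma_n$ is surjective.

Let $V_0$ be the central subgroup of $V$ generated by the commutators $v^{-1}\tilde x_\lambda v\tilde x_\lambda^{-1}$, where $\bar v$ centralizes $x_\lambda$. For such a $v$, \eqref{eqrel} gives $v[x_\lambda]=[x_\lambda]v=\tilde x_\lambda v\tilde x_\lambda^{-1}[x_\lambda]$. As $n_\lambda\geq1$, it follows that $V_0$ fixes $r$. On the other hand, the rules
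$$[x]\mapsto[x]\quad(x\in R),\qquad [\bar vx_\lambda\bar v^{-1}]\mapsto v\tilde x_\lambda v^{-1}$$
are well defined modulo $V_0$ and compatible with conjugation. They therefore define a homomorphism $\Gamma\to V/V_0$ which induces the projection on $V$. If $vr$ and $v'r$ have the same image in $\Gamma$, then $v\equiv v'$ modulo $V_0$, and so $vr=v'r$.
\end{proof}

\section{Arc complexes with restricted labels}

\subsection{Basic definitions.}
Let $\Lambda$ be $\ZZ$ or $\QQ$. Let $n\in\ZZ_{\geq1}^k$, let $D$ be a marked disc with $|n|$ points, and let $b$ be an interior point of $J$. Let $T$ be an \emph{arbitrary} subset of $c$.

\begin{defn}
The module $K_p^T(n)$ is the free $\Lambda$-module on the pairs $(\rho,\sigma)$ such that
\begin{itemize}
\item $\rho$ is a cover of $D$ of multidegree $n$,
\item $\sigma=(\alpha_1,\dots,\alpha_p)$ is a system starting at $b$ with labels in $T$,
\item the restriction of $\rho$ to $D_\sigma$ is full.
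\end{itemize}
The module $\bar K{}_p^T(n)$ is free on the quadruples $(f,u,\sigma,t)$. Here $f:\Sigma\to\{1,\dots,k\}$ takes each value $\lambda$ exactly $n_\lambda$ times, $u\in\Gamma_n$, $\sigma$ is a system of $p$ arcs starting at $b$, and $t\in T^p$. We require that $t_j\in c_\lambda$ if the end point of $\alpha_j$ has colour $\lambda$, and that every colour occurs in $D_\sigma$.
\end{defn}

Deleting an arc enlarges $D_\sigma$ and so preserves these conditions. With the differential $\sum_j(-1)^{j-1}(\text{delete }\alpha_j)$ we obtain complexes $K^T(n)$ and $\bar K{}^T(n)$ of $\Br(D)$-modules in degrees $p\geq0$. Recording the classes of the branch points, the lifting invariant and the labels defines an equivariant chain map $K^T(n)\to\bar K{}^T(n)$. Let $C^T(n)$ be its mapping cone.

Let $L$ stand for $K$, $\bar K$ or $C$, and consider the hyperhomology
$$M_d^T(n)=H_d\bigl(\Br(D);L^T(n)\bigr).$$
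It vanishes for $d<0$. We set it equal to zero if some $n_\lambda\leq0$. For $T=\emptyset$ and $n\in\ZZ_{\geq1}^k$ we have
\begin{equation}\label{eqempty}
M_d^\emptyset(n)=H_d(\Hur_n;\Lambda)\ \text{ if }L=K,\qquad
M_d^\emptyset(n)=\bigoplus_{u\in\Gamma_n}H_d(\Conf_n;\Lambda)\ \text{ if }L=\bar K.
\end{equation}

The constructions in Section~\ref{secss} are written out for $K$. They consist in cutting $D$ along a system with labels $t_1,\dots,t_p$, and in the reverse operation. For $\bar K$, cutting means that $f$ is restricted and $u$ is divided by $[t_1]\cdots[t_p]$. The division is on the right if the left part of $J$ is the new base interval, and on the left otherwise. With this convention the constructions commute with $K\to\bar K$, so they apply to $\bar K$ and $C$ as well.

\subsection{Unions of classes.}
The induction starts from the following estimate.

\begin{lem}\label{lembase}
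If $T$ is a union of classes and $n_T>d+|c|$, then $M_d^T(n)=0$.
\end{lem}

\begin{proof}
It suffices to show that $K^T(n)$ and $\bar K{}^T(n)$ have no homology in degrees $<n_T-|c|$. The condition on the labels now only says that the arcs end in a certain set of $n_T$ points.

Define a complex $P$ like $K^T(n)$, but without the condition of fullness. Call the support of $\rho|_{D_\sigma}$ the support of $(\rho,\sigma)$. It can only grow when an arc is deleted. For a closed set $R$, the pairs with support contained in $R$ therefore span a quotient complex $P_R$ of $P$. Those with support equal to $R$ span a subcomplex $P_R^\circ$ of $P_R$. We have $P_c^\circ=K^T(n)$.

We claim that $P_R$ has homology only in degree $n_T$. Let $(\rho,\sigma)$ be a basis element of $P_R$ with labels $t_1,\dots,t_p$. Deleting $\alpha_j$ appends the entry
$$t_j'=(t_1\cdots t_{j-1})\,t_j\,(t_1\cdots t_{j-1})^{-1}$$
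to the tuple of $D_\sigma$. Call $\alpha_j$ \emph{inner} if $t_j'\in R$, and \emph{outer} otherwise. Deleting an outer arc gives zero in $P_R$. Deleting an inner arc $\alpha_j$ leaves $t_l'$ unchanged for $l<j$ and replaces it by $t_j'^{-1}t_l't_j'$ for $l>j$. Since $R$ is closed, all remaining arcs keep their status.

Hence $P_R$ is a direct sum of complexes indexed by $\rho$ and by the system $\tau$ of outer arcs. The indices are the basis elements $(\rho,\tau)$ all of whose arcs are outer. If $\sigma\supseteq\tau$ is any system with labels in $T$, then $(\rho,\sigma)$ lies in $P_R$ and the arcs of $\sigma\setminus\tau$ are inner, so the outer part of $\sigma$ is $\tau$. The summand of $(\rho,\tau)$ is thus the augmented chain complex of the link of $\tau$, with the empty simplex in degree $|\tau|$. This link is the complex of systems in $D_\tau$ from the $|\tau|+1$ copies of $b$ to a set of $n_T-|\tau|$ points. The claim follows from Prop.~\ref{propHW}.

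The quotient $P_R/P_R^\circ$ has a filtration whose subquotients are the $P_{R'}^\circ$ with $R'\subsetneq R$. By induction on $|R|$, the exact sequence
$$H_{d+1}(P_R/P_R^\circ)\longrightarrow H_d(P_R^\circ)\longrightarrow H_d(P_R)$$
shows that $H_d(P_R^\circ)=0$ for $d<n_T-|R|$. For $R=c$ this is the assertion about $K^T(n)$.

For $\bar K{}^T(n)$, define the support of $(f,u,\sigma,t)$ to be the union of the classes whose colours occur in $D_\sigma$, and let $R$ run through the unions of classes. Call an arc inner if its label lies in $R$. The same argument applies. The summands are now the chain complexes of links whose arcs are decorated with their labels, and these are covered by the last sentence of Prop.~\ref{propHW}.
\end{proof}

\subsection{Stabilization maps and spectral sequences.}\label{secss}
Fix an interior point $b'$ of $J$ to the right of $b$. Let $x\in c$, let $D$ have $|n|+1$ marked points, and let $\tau$ be an arc starting at $b'$. Extending covers from $D_\tau$ to $D$ by giving $\tau$ the label $x$ defines a chain map $L^T(n)\to L^T(n+e_x)$, equivariant for $\Br(D_\tau)\to\Br(D)$. The induced map
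$$s_x:M_d^T(n)\longrightarrow M_d^T(n+e_x)$$
does not depend on $\tau$, because $\Br(D)$ is transitive on these arcs. For $T=\emptyset$ and $L=K$ it is the map of Section~\ref{sectuples}.

\begin{lem}\label{lemops}
\begin{enumerate}
\item One has $s_ys_x=s_xs_{xyx^{-1}}$ for all $x,y\in c$.
\item If $x\in T$, then $s_x=0$ on $M_d^T(n)$.
\item There is a first quadrant spectral sequence
$$E^1_{p,j}=\bigoplus_{t\in T^p}M_j^\emptyset(n-e_t)\ \Longrightarrow\ M^T_{p+j}(n).$$
The map $s_x$ comes from a map of these spectral sequences which acts on the summand of $t$ as $s_{x'}$, where $x'=(t_1\cdots t_p)x(t_1\cdots t_p)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The left side is the extension across two arcs starting at $b'$ with labels $(x,y)$. Sliding the second arc over the first does not change the cut disc and gives the labels $(xyx^{-1},x)$.

(ii) Move the initial point of $\tau$ along $J$ to $b$. This gives an arc $\alpha$ with label $x$ which lies outside $D_\tau$ and is fixed by $\Br(D_\tau)$. Let $(\rho,\sigma)$ be a basis element of degree $p$ on $D_\tau$, and let $\rho'$ be the extension of $\rho$. Then $(\rho',\sigma\cup\alpha)$ is a basis element on $D$, because $x\in T$ and $D_{\sigma\cup\alpha}=(D_\tau)_\sigma$. The map $(\rho,\sigma)\mapsto(-1)^p(\rho',\sigma\cup\alpha)$ is an equivariant null-homotopy of the chain map defining $s_x$.

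(iii) Filter by the number of arcs, and apply Shapiro's lemma and the facts of Section~\ref{secarcs}. The label $x'$ results from sliding $\tau$ over the $p$ arcs.
\end{proof}

The next lemma compares two sets of labels.

\begin{lem}\label{lemtwo}
Let $T,T'\subseteq c$. There are modules $W_h(n)$, $h\geq0$, with the following properties.
\begin{enumerate}
\item $W_h(n)=0$ if $M^{T'}_{h-p}(n-e_t)=0$ for all $p\geq0$ and all $t\in T^p$.
\item There is a first quadrant spectral sequence
$$E^1_{r,j}=\bigoplus_{x\in(T')^r}M_j^T(n-e_x)\ \Longrightarrow\ W_{r+j}(n).$$
Write $\xi\otimes x$ for an element $\xi$ of the summand of $x$. On the columns $r=1$ and $r=2$ the differential is
$$d^1(\xi\otimes x)=s_x\xi,\qquad d^1\bigl(\xi\otimes(x,y)\bigr)=s_x\xi\otimes y-s_{xyx^{-1}}\xi\otimes x.$$
\end{enumerate}
\end{lem}

\begin{proof}
Consider the triples $(\rho,\sigma,\tau)$ in which $\rho$ is a cover of multidegree $n$, $\sigma$ starts at $b$ and has labels in $T$, and $\tau$ starts at $b'$ and has labels in $T'$. We require that $\sigma\cup\tau$ is a system and that $\rho$ is full on the disc cut along it. Deletion of arcs makes the span of these triples a double complex of $\Br(D)$-modules. Let $W_h(n)$ be the hyperhomology of its total complex.

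Filter first by the number $p$ of arcs in $\sigma$. Fix $\sigma$ and its labels $t$, and take the \emph{right} part of $J$ as the base interval of $D_\sigma$. Then the labels of $\tau$ are the same in $D_\sigma$ as in $D$. Fullness does not depend on the base interval. So the triples with this $\sigma$ and $t$ span $K^{T'}(n-e_t)$. Shapiro's lemma gives (i).

Now filter by the number $r$ of arcs in $\tau$. The triples with a fixed $\tau$ and fixed labels $x$ span $K^T(n-e_x)$ on $D_\tau$, which gives the spectral sequence. The first formula is the definition of $s_x$. Suppose that $\tau$ has two arcs with labels $(x,y)$. Deleting the first arc extends across an arc with label $x$ and retains $y$. To delete the second, slide it over the first. This extends across an arc with label $xyx^{-1}$ and retains $x$.
\end{proof}

\section{The stable range of Hurwitz spaces}

\subsection{Descending induction on the set of labels.}

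\begin{prop}\label{propind}
Let $Y\subseteq c$ be a union of classes. Let $\mathcal T$ be a family of subsets of $Y$ which contains, with any set, all larger subsets of $Y$. Let $\mu:\ZZ^k\to\ZZ$ satisfy
$$\mu(n)\leq\mu(n+e_\lambda)\leq\mu(n)+1\qquad\text{for all }n\text{ and }\lambda.$$
Suppose that every $T\in\mathcal T$ for which $R=Y\setminus T$ is closed has one of the following properties.
\begin{itemize}
\item[\rm(a)] $T$ is a union of classes, and $n_T\geq\mu(n)$ for all $n\in\ZZ^k_{\geq1}$.
\item[\rm(b)] For all $d$ and $n$ one has $M_d^T\bigl(n+m\sum_{x\in R}e_x\bigr)=0$ if $m$ is sufficiently large.
\end{itemize}
Then for every $T\in\mathcal T$,
$$M_d^T(n)=0\qquad\text{whenever}\qquad\mu(n)\geq3d+3|Y\setminus T|+|c|+1.$$
\end{prop}

\begin{proof}
Put $R=Y\setminus T$. We argue by induction on $|R|$ and, for fixed $T$, by induction on $d$. Write $F=3d+3|R|+|c|+1$. We first prove the following for every $a\in R$:
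\begin{equation}\label{eqsa}
s_a:M_d^T(n-e_a)\to M_d^T(n)\quad\text{is }
\begin{cases}\text{surjective}&\text{if }\mu(n)\geq F-1,\\
\text{injective}&\text{if }\mu(n)\geq F\text{ and }R\text{ is closed.}\end{cases}
\end{equation}

Apply Lem.~\ref{lemtwo} to $T$ and $T'=T\cup\{a\}$. The proposition is already known for $T'$ in all degrees. Since $\mu(n-e_t)\geq\mu(n)-p$ for $t\in T^p$, Lem.~\ref{lemtwo}(i) gives
\begin{equation}\label{eqW}
W_d(n)=0\ \text{ if }\mu(n)\geq F-3,\qquad W_{d+1}(n)=0\ \text{ if }\mu(n)\geq F.
\end{equation}
The proposition is also known for $T$ in degrees $j<d$. In the spectral sequence of Lem.~\ref{lemtwo}(ii) we therefore have
\begin{equation}\label{eqE}
E^1_{r,j}=0\qquad\text{if }j<d\text{ and }\mu(n)\geq F-3(d-j)+r.
\end{equation}

Let $\mu(n)\geq F-1$. The higher differentials into the position $(0,d)$ start at $(r,d-r+1)$ with $r\geq2$. These terms vanish by \eqref{eqE}, because $F-3(r-1)+r\leq F-1$. Hence $E^2_{0,d}=E^\infty_{0,d}$, which is zero by \eqref{eqW}. So $M_d^T(n)$ is the sum of the images of the $s_x$ with $x\in T'$. By Lem.~\ref{lemops}(ii) only $s_a$ contributes. This proves surjectivity.

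Let $\mu(n)\geq F$ and let $R$ be closed. The higher differentials into $(1,d)$ start at $(r+1,d-r+1)$ with $r\geq2$. These terms vanish by \eqref{eqE}, because $F-3(r-1)+r+1\leq F$. Hence $E^2_{1,d}=0$ by \eqref{eqW}. Consider the component of $d^1(\xi\otimes(x,y))$ in the summand of $a$.
\begin{itemize}
\item For $x,y\in T$ there is none, and for $x=y=a$ the two terms cancel.
\item For $x\in T$ and $y=a$ it is $s_x\xi=0$.
\item For $x=a$ and $y\in T$ it is $-s_{aya^{-1}}\xi$. Conjugation by $a$ preserves $Y$ and $R$, so $aya^{-1}\in T$ and this is zero too.
\end{itemize}
If $s_a\xi=0$, then $\xi\otimes a$ is a cycle, hence a boundary, and so $\xi=0$. This proves \eqref{eqsa}.

Now let $\mu(n)\geq F$. Suppose that $R$ is not closed. Then there are $x,y\in R$ with $xyx^{-1}\in T$. Since $\mu(n-e_y)\geq F-1$, \eqref{eqsa} shows that
$$s_ys_x:M_d^T(n-e_x-e_y)\longrightarrow M_d^T(n)$$
is surjective. By Lem.~\ref{lemops}(i),(ii) this map equals $s_xs_{xyx^{-1}}=0$. So $M_d^T(n)=0$.

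Suppose that $R$ is closed. In case (a) the assertion follows from Lem.~\ref{lembase}. In case (b), since $\mu$ is monotone, repeated use of \eqref{eqsa} embeds $M_d^T(n)$ into $M_d^T(n+m\sum_{x\in R}e_x)$ for every $m\geq0$. The latter vanishes for large $m$.
\end{proof}

Condition (b) asks for no estimate at all. When a class is divided between $T$ and its complement, it follows from the next lemma.

\begin{lem}\label{lemqual}
Suppose that $T$ meets $c_\lambda$. For every $d$ there is a bound such that $M_d^T(n)=0$ whenever $n_\lambda$ exceeds it.
\end{lem}

\begin{proof}
Let $x\in T\cap c_\lambda$. By \eqref{eqempty}, Thm.~\ref{thmLL}(i) and the five lemma, every conjugate $x'$ of $x$ induces isomorphisms $s_{x'}:M_j^\emptyset(n')\to M_j^\emptyset(n'+e_\lambda)$ for all $j\leq d+1$, once $n'_\lambda$ is large. So for large $n_\lambda$ the map of spectral sequences in Lem.~\ref{lemops}(iii) is an isomorphism on $E^1_{p,j}$ for $p+j\leq d+1$. Hence $s_x$ is injective on $M_d^T(n)$. It is also zero, by Lem.~\ref{lemops}(ii).
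\end{proof}

\subsection{Integral homology.}

\begin{thm}\label{thmint}
Let $x\in c_\lambda$ and $i\geq0$. If $n_\lambda\geq3i+4|c|$, then
$$s_x:H_i(\Hur_n;\ZZ)\longrightarrow H_i(\Hur_{n+e_\lambda};\ZZ)$$
is an isomorphism.
\end{thm}

\begin{proof}
Take $L=K$, $\Lambda=\ZZ$, $Y=c_\lambda$ and $\mu(n)=n_\lambda$, and let $\mathcal T$ consist of the nonempty subsets of $c_\lambda$. The set $T=c_\lambda$ satisfies (a). All other members of $\mathcal T$ satisfy (b), by Lem.~\ref{lemqual}. So Prop.~\ref{propind} gives
$$M_d^{\{x\}}(n)=0\qquad\text{for }n_\lambda\geq F(d):=3d+4|c|-2.$$

The rest is the usual stability argument. For $T=\{x\}$ the spectral sequence of Lem.~\ref{lemops}(iii) has $E^1_{p,j}=H_j(\Hur_{n-pe_\lambda})$. All labels are equal, so each of the $p$ deletions induces $s_x$. Thus $d^1$ is $s_x$ for odd $p$ and zero for even $p$. For even $p$, the term $E^2_{p,j}$ is the cokernel of the map $s_x$ with target $H_j(\Hur_{n-pe_\lambda})$. For odd $p$, it is the kernel of the map $s_x$ with target $H_j(\Hur_{n-(p-1)e_\lambda})$.

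We show by induction on $i$ that the map $s_x$ with target $H_i(\Hur_n)$ is surjective for $n_\lambda\geq F(i)$ and injective for $n_\lambda\geq F(i+1)$. This means that $E^2_{h-i,i}=0$ if $h\in\{i,i+1\}$ and $n_\lambda\geq F(h)$. The abutment vanishes in degree $h$. The higher differentials into this term start at positions $(p,j)$ with $j<i$ and $p+j=h+1$, so that $p\geq2$. If $p$ is even, then $n_\lambda-p\geq F(h)-3(p-1)=F(j)$. If $p$ is odd, then $n_\lambda-p+1\geq F(h)-3(p-2)=F(j+1)$. In both cases $E^2_{p,j}=0$ by induction, and hence $E^2_{h-i,i}=0$.

Since $F(i+1)=3i+4|c|+1$, the theorem follows on replacing $n$ by $n+e_\lambda$.
\end{proof}

\begin{rem}
The slope $3$ cannot be replaced by a number less than $2$. For $G=\ZZ/2$ the space $\Hur_n$ is the classifying space of the braid group on $n$ strands, whose $i$-th homology with coefficients in $\FF_2$ is not stable before $n=2i$ (see \cite{Cohen}).
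\end{rem}

\subsection{Rational homology.}
Over $\FF_q$ the multiplicities $n_\lambda$ have to be constant along the orbits of $x\mapsto x^q$ on the classes, and these orbits can be long. So we need a result in which the classes are counted together.

\begin{thm}\label{thmrat}
Let $n\in\ZZ^k_{\geq1}$ and $i\geq0$ satisfy $\nu(n)\geq3i+4|c|+4$. Then the lifting invariant is a bijection $\pi_0(\Hur_n)\to\Gamma_n$, and for every component $Z$ of $\Hur_n$ the map
$$H_i(Z;\QQ)\longrightarrow H_i(\Conf_n;\QQ)$$
is an isomorphism.
\end{thm}

\begin{proof}
Take $L=C$, $\Lambda=\QQ$, $Y=c$ and $\mu=\nu$, and let $\mathcal T$ consist of all subsets of $c$. Let $R=c\setminus T$ be closed. There are three cases.

If $R$ is not a union of classes, then some class meets both $R$ and $T$. So (b) holds by Lem.~\ref{lemqual}.

If $R$ is a union of classes which does not generate $G$, then it generates a proper normal subgroup. Every class outside this subgroup lies in $T$. So $n_T\geq\nu(n)$, which is (a).

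Finally, let $R$ be a union of classes which generates $G$. By \eqref{eqempty}, Thm.~\ref{thmLL}(ii) and Lem.~\ref{lemCP}, we have $M_j^\emptyset(n')=0$ for all $j\leq d$ as soon as $n'_\lambda$ is large for all $c_\lambda\subseteq R$. The spectral sequence of Lem.~\ref{lemops}(iii) then gives (b).

We apply Prop.~\ref{propind} to $T=\emptyset$. The hyperhomology of the cone vanishes in every degree $d$ with $\nu(n)\geq3d+4|c|+1$, in particular for $d\leq i+1$. Hence
$$H_j(\Hur_n;\QQ)\longrightarrow\bigoplus_{u\in\Gamma_n}H_j(\Conf_n;\QQ)$$
is bijective for $j\leq i$. This map sends the homology of a component to the summand of its lifting invariant. The cases $j=0$ and $j=i$ give the two assertions.
\end{proof}

Two standard estimates complement this theorem. We write $b_i$ for rational Betti numbers.

\begin{lem}\label{lembetti}
One has $b_i(\Conf_n)\leq(2k^2)^i$ and $\sum_ib_i(\Hur_n)\leq(2|c|)^{|n|}$.
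\end{lem}

\begin{proof}
By \cite{Cohen}, $\bigoplus_nH_*(\Conf_n;\QQ)$ is the free Gerstenhaber algebra on $k$ generators of degree $0$. It is spanned by products of generators and of left-normed brackets of generators. A bracket with $l\geq2$ letters has degree $l-1$, and there are $k^l\leq k^{2(l-1)}$ such brackets. In a given multidegree, the brackets in a product determine the remaining generators. Since $i$ has at most $2^i$ compositions, the first bound follows.

The Salvetti complex is a classifying space with $2^{N-1}$ cells for the braid group on $N=|n|$ strands. The covering $\Hur_n$ has degree at most $|c|^N$. This gives the second bound.
\end{proof}

\section{Galois realizations over finite fields}

\subsection{Hurwitz schemes and patching.}\label{secschemes}
Let $q$ be prime to $|G|$. We use the following facts, for which see \cite{EVW}, Section~7, and \cite{LWZB}, Sections~10 and~11. For every $N$ there is a scheme $\mathcal H_N$ over $\ZZ[1/|G|]$, finite \'etale over the scheme of configurations of $N$ points in the affine line. Its points over a field classify the geometrically connected Galois $G$-covers of $\PP^1$ with exactly $N$ geometric branch points, unramified at $\infty$, together with a rational point above $\infty$. The space $\mathcal H_N(\CC)$ is the covering attached to the generating $N$-tuples in $G\setminus\{1\}$ with product $1$.

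Specialization identifies the components of $\mathcal H_N$ over $\bar\FF_q$ with those over $\CC$. For a suitable prime $\ell'\nmid q$, the $\ell'$-adic Betti numbers of a component over $\bar\FF_q$ equal the rational Betti numbers of the corresponding complex component. For a normal subgroup $G_0$, the number of branch points with inertia group not contained in $G_0$ is locally constant on $\mathcal H_N$.

If $Z$ is a smooth variety of pure dimension $N$ over $\FF_q$, then the trace formula and Poincar\'e duality give
\begin{equation}\label{eqtrace}
q^{-N}|Z(\FF_q)|=\sum_i(-1)^i\,\mathrm{trace}\bigl(\Frob_q^{-1},H^i(Z_{\bar\FF_q},\QQ_{\ell'})\bigr),
\end{equation}
where $\Frob_q$ is the geometric Frobenius. By \cite{Deligne}, the eigenvalues in the $i$-th term have absolute value at most $q^{-i/2}$.

A component defined over $\FF_q$ will come from the patching construction, in the following form (\cite{Harbater}; see also \cite{Liu}, \cite{HV}).

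\begin{thm}[Harbater]\label{thmpatch}
Let $F=\FF_q((u))$, and let $G$ be generated by cyclic subgroups $G_1,\dots,G_r$. For each $j$ let $Y_j\to\PP^1_F$ be a geometrically connected $G_j$-cover which is totally split at $\infty$. Then there is a geometrically connected $G$-cover of $\PP^1_F$ which is totally split at $\infty$ and whose branch locus is the disjoint union of copies of the branch loci of the $Y_j$. Its inertia groups are conjugate to those of the $Y_j$ at the corresponding points.
\end{thm}

\begin{lem}\label{lemcomp}
For arbitrarily large $N$, the scheme $\mathcal H_N\otimes\FF_q$ has a geometrically irreducible component with the following property. For every proper normal subgroup $G_0$ of $G$, the covers in this component have at least $N/2$ branch points whose inertia group is not contained in $G_0$.
\end{lem}

\begin{proof}
Let $h=\varphi(|G|)$, let $m$ be a positive multiple of $h|G|$, and let $P\in\FF_q[t]$ be irreducible of degree $m$. The maximal real subfield of the $P$-th cyclotomic function field is a regular cyclic extension of $\FF_q(t)$ of degree $(q^m-1)/(q-1)$. It is totally ramified at $P$, unramified elsewhere, and totally split at $\infty$ (\cite{Rosen}, Chap.~12). Its degree is divisible by $(q^m-1)/(q^h-1)$, which is congruent to $m/h\equiv0$ modulo $|G|$. So for every $g\in G\setminus\{1\}$ there is a geometrically connected $\langle g\rangle$-cover, split at $\infty$, with exactly $m$ geometric branch points, all totally ramified.

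Apply Thm.~\ref{thmpatch} to these $|G|-1$ covers. We obtain a point of $\mathcal H_N$ over $\FF_q((u))$ with $N=m(|G|-1)$. The number of its branch points with inertia not contained in $G_0$ is $m(|G|-|G_0|)\geq N/2$. The component of $\mathcal H_N\otimes\FF_q$ through this point is smooth, and its field of constants embeds into $\FF_q((u))$. Hence it is geometrically irreducible.
\end{proof}

\subsection{The polynomial bound.}

\begin{thm}\label{thmgalois}
Let $G$ be a finite group, and let $q$ be a prime power with $\gcd(q,|G|)=1$ and $q>(2|G|)^{12}$. Then $G$ is the Galois group of a regular extension of $\FF_q(t)$. Consequently $G$ occurs regularly over $F(t)$ for every field $F$ containing $\FF_q$.
\end{thm}

\begin{proof}
We may assume that $G\neq1$. Let $Z$ be a component as in Lem.~\ref{lemcomp}. Let $c$ be the union of the classes which occur in the tuples of the corresponding complex component. That component is then a component of $\Hur_n$ for some $n\in\ZZ^k_{\geq1}$ with $|n|=N$ and $\nu(n)\geq N/2$.

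Since $k\leq|c|\leq|G|-1$, Thm.~\ref{thmrat} applies to all $i\leq(N/2-4|G|)/3$. For these $i$, Lem.~\ref{lembetti} bounds the $i$-th Betti number of $Z$ by $(2|G|^2)^i$. The sum of the remaining Betti numbers is at most $(2|G|)^N$. The term $i=0$ in \eqref{eqtrace} equals $1$. Therefore
$$\bigl|\,q^{-N}|Z(\FF_q)|-1\,\bigr|\ \leq\ \sum_{i\geq1}\Bigl(\frac{2|G|^2}{q^{1/2}}\Bigr)^i\ +\ q^{2|G|/3}\Bigl(\frac{2|G|}{q^{1/12}}\Bigr)^N.$$
As $q>(2|G|)^{12}$, the series is less than $1/2$, and the last term tends to zero as $N\to\infty$. So $Z(\FF_q)\neq\emptyset$ for large $N$. A point of $Z(\FF_q)$ is a geometrically connected $G$-cover of $\PP^1_{\FF_q}$. The last assertion follows by extension of constants.
\end{proof}

For a single class one has $\nu(n)=n$, and the exponent $12$ becomes $6$.

\begin{cor}\label{corCL}
Let $\ell$ be an odd prime and let $A\neq0$ be a finite abelian $\ell$-group. Let $q$ be odd, with $\ell\nmid q(q-1)$ and $q>(2|A|)^6$. For odd $N$, the average over all squarefree $f\in\FF_q[t]$ of degree $N$ of the number of surjections from the class group of $\FF_q[t,\sqrt f\,]$ onto $A$ is
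$$1+O_{A,q}\Bigl(\bigl(2|A|\,q^{-1/6}\bigr)^N\Bigr).$$
In particular it tends to $1$ as $N\to\infty$.
\end{cor}

\begin{proof}
Let $G=A\rtimes\{\pm1\}$, and let $c$ be its class of involutions, so that $|c|=|A|$. We use two facts from \cite{EVW}, Section~8. First, the average equals $|X_N(\FF_q)|/(q^N-q^{N-1})$. Here $X_N$ is a finite \'etale cover of the configuration scheme whose complex points are $\Hur_N/G$, and the comparison of Betti numbers in Section~\ref{secschemes} holds for it. Second, for large $N$ exactly one geometric component $Z$ of $X_N$ is defined over $\FF_q$, because $\ell\nmid q-1$.

The complex component corresponding to $Z$ lies between a component of $\Hur_N$ and $\Conf_N$ in a tower of finite coverings. By Thm.~\ref{thmrat} and transfer, it has the Betti numbers of $\Conf_N$ in degrees $i\leq(N-4|A|-4)/3$. Pull-back from the configuration scheme to $Z$ is injective on cohomology, so in these degrees it is an isomorphism, compatible with Frobenius. The configuration scheme has $q^N-q^{N-1}$ points. Comparing \eqref{eqtrace} for the two varieties and using Lem.~\ref{lembetti} in the remaining degrees, we get
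$$|X_N(\FF_q)|=|Z(\FF_q)|=q^N-q^{N-1}+O_{A,q}\bigl((2|A|)^Nq^{5N/6}\bigr).$$
Dividing by $q^N-q^{N-1}$ gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cohen} F.~R. Cohen. The homology of $\mathcal C_{n+1}$-spaces, $n\geq0$. In \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533. Springer, 1976.

\bibitem{Deligne} P.~Deligne. La conjecture de Weil. II. \emph{Publ. Math. IH\'ES} 52 (1980), 137--252.

\bibitem{Det} M.~Dettweiler. On the $\ell$-adic Fourier transform and the determinant of the middle convolution. arXiv preprint, 2015.

\bibitem{DR} M.~Dettweiler and S.~Reiter. On Galois realizations of special linear groups. Companion article to \cite{Det}.

\bibitem{EVW} J.~S. Ellenberg, A.~Venkatesh and C.~Westerland. Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields. \emph{Ann. of Math.} 183 (2016), 729--786.

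\bibitem{FV} M.~D. Fried and H.~V\"olklein. The inverse Galois problem and rational points on moduli spaces. \emph{Math. Ann.} 290 (1991), 771--800.

\bibitem{HV} D.~Haran and H.~V\"olklein. Galois groups over complete valued fields. \emph{Israel J. Math.} 93 (1996), 9--27.

\bibitem{Harbater} D.~Harbater. Galois coverings of the arithmetic line. In \emph{Number theory (New York, 1984--85)}, Lecture Notes in Math. 1240, 165--195. Springer, 1987.

\bibitem{HW} A.~Hatcher and N.~Wahl. Stabilization for mapping class groups of 3-manifolds. \emph{Duke Math. J.} 155 (2010), 205--269.

\bibitem{LL0} A.~Landesman and I.~Levy. The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces. arXiv preprint, 2024.

\bibitem{LL1} A.~Landesman and I.~Levy. Homological stability for Hurwitz spaces and applications. arXiv:2503.03861.

\bibitem{LL2} A.~Landesman and I.~Levy. The stable homology of Hurwitz modules and asymptotic moments of Selmer groups. arXiv preprint, 2025.

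\bibitem{Liu} Q.~Liu. Tout groupe fini est un groupe de Galois sur $\QQ_p(T)$, d'apr\`es Harbater. \emph{Contemp. Math.} 186 (1995), 261--265.

\bibitem{LWZB} Y.~Liu, M.~M. Wood and D.~Zureick-Brown. A predicted distribution for Galois groups of maximal unramified extensions. \emph{Invent. Math.} 237 (2024), 49--116.

\bibitem{Pop} F.~Pop. Embedding problems over large fields. \emph{Ann. of Math.} 144 (1996), 1--34.

\bibitem{RW} O.~Randal-Williams. Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields (after Ellenberg, Venkatesh, and Westerland). S\'eminaire Bourbaki, \emph{Ast\'erisque} 422 (2020).

\bibitem{Rosen} M.~Rosen. \emph{Number theory in function fields}. Graduate Texts in Math. 210. Springer, 2002.

\bibitem{Wood} M.~M. Wood. An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland. \emph{Res. Math. Sci.} 8 (2021), article 21.

\end{thebibliography}

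\end{document}
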